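\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{propos}[lemma]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Dis}{Dis}
\DeclareMathOperator{\AvDis}{AvDis}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Leb}{Leb}

\title{The optimal discrepancy of online thinning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Independent uniform points of $[0,1)^d$ arrive one at a time. An overseer may discard a point, but is then obliged to keep the next one. We determine how evenly the kept points can be spread: in every dimension, the optimal discrepancy of the resulting sequence with respect to axis-parallel boxes is of order $\log^{d+1/2}n$. If discarding is permitted only with probability $\beta$, the order is $\beta^{-1}\log^{d+1/2}n$. The best previous upper bound was $O(\log^{d+1}n)$. The lower bound holds for the average prefix, and persists if the overseer has any fixed number of choices and knows the future.
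\end{abstract}
\smallskip
\noindent\textbf{Keywords.} Thinning, two-choices, $(1+\beta)$-choice, discrepancy, balanced allocation, subsampling, Haar functions.

\section{Introduction and Results}

Fix $d\ge1$ and $\beta\in(0,1]$, and let $Q=[0,1)^d$. Points $Z_1,Z_2,\dots$ are placed in $Q$ as follows. For each point a \emph{primary} location is drawn uniformly at random. With probability $\beta$, independently of everything else, an overseer is permitted to reject it. After a rejection the point goes to a fresh uniform \emph{secondary} location, which cannot be refused. A possibly randomized rule for making these decisions, on the basis of the past and of the current primary location, is a \emph{$(1+\beta)$-thinning strategy}. The case $\beta=1$ is called \emph{two-thinning}.

The overseer wants every box to receive its share of the points. For $Z^n=(Z_1,\dots,Z_n)$ write
\[
\Dis(Z^n)=\sup_B\Big|\,|\{i\le n: Z_i\in B\}|-n|B|\,\Big|,\qquad \AvDis(Z^n)=\frac1n\sum_{t=1}^n\Dis(Z^t),
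\]
where $B$ ranges over the boxes $\prod_i[a_i,b_i)\subset Q$. Our main result identifies the best that the overseer can do, up to a factor depending only on the dimension.

\begin{thm}\label{thm:main}
For every $d\ge1$ there are constants $c_d,C_d>0$ such that the following holds for all $\beta\in(0,1]$. There is a $(1+\beta)$-thinning strategy for which, almost surely,
\[
\limsup_{n\to\infty}\frac{\Dis(Z^n)}{\log^{d+1/2}n}\le\frac{C_d}{\beta}.
\]
Conversely, under every $(1+\beta)$-thinning strategy, almost surely,
\[
\liminf_{n\to\infty}\frac{\AvDis(Z^n)}{\log^{d+1/2}n}\ge\frac{c_d}{\beta}.
\]
\end{thm}

Neither additional choices nor foresight can improve the exponent.

\begin{thm}\label{thm:offline}
For all integers $d,k\ge1$ there is $c_{d,k}>0$ such that the following holds for large $n$. Let $X_1,\dots,X_{kn}$ be independent and uniform in $Q$. With probability at least $1-e^{-n}$, every subsequence $Z^n$ of length $n$ satisfies $\AvDis(Z^n)\ge c_{d,k}\log^{d+1/2}n$.
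\end{thm}

\subsection{Discussion}

\textbf{From bins to boxes.}
Feldheim and Gurel-Gurevich \cite{FG} found the exact power of two-thinning when the sets to be balanced are $n$ disjoint bins: the optimal maximum load for $\Theta(n)$ balls is $(1+o(1))\sqrt{8\log n/\log\log n}$. More rejections and more balls were studied in \cite{FL,LS,FGL}. The model itself was introduced by Dwivedi, Feldheim, Gurel-Gurevich and Ramdas \cite{DFGR} for the problem treated here, in which the sets overlap and appear at all scales. They obtained discrepancy $O(\beta^{-1}\log^{2d+1}n)$, and conjectured that a greedy variant of their strategy gives $O(\log^{d+1}n)$. The latter bound was recently attained by Ezeunala, Jha and Jiang \cite{EJJ} with a different, linear, rule. It was not known whether thinning can reach the bound $O(\log^dn)$ of deterministic sequences such as Halton's \cite{Hal}. Theorem~\ref{thm:main} shows that the conjectured bound can be beaten and that Halton's cannot be reached.

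\textbf{More choice.}
For the maximum load, two choices are exponentially better than two-thinning \cite{ABKU,FG}. For boxes, Theorems~\ref{thm:main} and~\ref{thm:offline} show that they gain at most a constant factor. In particular, $\log^{3/2}n$ is the optimal order for two-choice subdivision of an interval, a problem which goes back to Benjamini (see \cite{DFGR}). Our proof of the lower bound in Theorem~\ref{thm:main} also applies, unchanged, to the $(1+\beta)$-choice model of \cite{PTW}.

\textbf{Two samples, colourings and privacy.}
The closest result that we know concerns a different problem, introduced by Smirnov and Vershynin \cite{SV1}, in which two random samples are matched to each other by deleting points from both. Lei \cite{Lei} proved that the optimal discrepancy of the worst prefix there has order $\log^{d+1/2}n$. His upper bound uses the Metropolis rule of \cite{SV2}, which relies on the walk being symmetric and on the freedom to suppress any of its steps. With one sample neither is available. The target $n|B|$ grows whatever the overseer does, and a region with too few points can be refilled only slowly.

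Sharp lower bounds for colourings of point sets were recently obtained by Wei \cite{Wei} in the plane and by Lei \cite{Lei} in all dimensions; see also \cite{Wen,BNU}. A lower bound for the worst prefix in our setting may well be deducible from these works. We give a direct proof, which bounds the average prefix and has the correct dependence on $\beta$. For $d=1$, our Lemma~\ref{lem:base} is essentially the additive-noise case of the lower bound for private counting in \cite{BDL}; see also \cite{HL}. Fisher information was connected with thinning in \cite{SV2}.

\textbf{The strategy.}
As in \cite{DFGR,EJJ}, we push each Haar coefficient of the error towards zero. Linear feedback of gain $q$, as in \cite{EJJ}, perturbs the density by about $\sqrt q$ at a typical place and leaves an error of about $q^{-1/2}\log^{d+1/2}n$. To keep the density bounded everywhere one needs $q\approx1/\log n$, which yields $\log^{d+1}n$. We use a constant gain instead, clip the perturbation, and treat the clipped part as noise to be corrected by a second feedback loop of smaller gain, and so on. As with the threshold strategy of \cite{FG}, the point is that whatever exceeds the threshold is sparse. The main work is to show that this overflow, although strongly dependent in space and time, concentrates like a weak white noise.

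\textbf{What remains.}
We make no claim about the running time of our strategy. We also do not determine the optimal discrepancy at a single time $n$ which is announced in advance.

\section{Preliminaries}

From here on $c,C$ denote positive constants which depend only on $d$ and may change from line to line. The first lemma is from \cite{DFGR}.

\begin{lemma}\label{lem:realize}
If the conditional density of $Z_{t+1}$ given $Z^t$ takes values in $[1-\frac\beta2,1+\frac\beta2]$ for every $t$, then the law of $Z$ is produced by some $(1+\beta)$-thinning strategy. Under any such strategy these densities take values in $[1-\beta,1+\beta]$.
\end{lemma}
\begin{proof}
The overseer can accept a primary location $x$ with any probability $f(x)\in[1-\beta,1]$, and the resulting density is $f+1-\int f$. To obtain the density $g$, take $f=g-\beta/2$.
\end{proof}

We shall round weights using a theorem of Kulkarni, Reis and Rothvoss \cite{KRR}.

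\begin{lemma}[Kulkarni, Reis and Rothvoss]\label{lem:KRR}
For all $m,r$ there is a randomized online algorithm which receives vectors $v_1,\dots,v_m$ in the unit ball of $\R^r$ one at a time and assigns to each a sign $s_i$, with the following property. If the vectors are fixed in advance, then for all $t\le m$, all unit vectors $\theta$ and all $u>0$,
\[
\Pr\Big(\Big|\sum_{i\le t}s_i\ip{v_i}{\theta}\Big|>u\Big)\le2e^{-cu^2},
\]
where $c$ is an absolute constant.
\end{lemma}

Let $N$ be a Poisson process of unit intensity on $\Omega=Q\times[0,T]$. For a function $F$ of the configuration write
\[
D_zF=F(N+\delta_z)-F(N),\qquad V(F)=\int_\Omega(D_zF)^2\,dz .
\]
Wu's inequality \cite{Wu} states that $\Ent(e^F)\le\E\big[e^F\int_\Omega\Phi(D_zF)\,dz\big]$, where $\Phi(x)=xe^x-e^x+1$ and $\Ent(X)=\E(X\log X)-\E X\log\E X$. The next consequence is derived as in \cite{BLM}.

\begin{lemma}\label{lem:conc}
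If $|D_zF|\le1$ for all $z$ and all configurations, then $\log\E e^{F-\E F}\le\log\E e^{2V(F)}$.
\end{lemma}
\begin{proof}
All exponential moments below are finite, since $|F|\le|F(\emptyset)|+N(\Omega)$ and $V(F)\le T$. Put $L=\log\E e^{2V(F)}$ and let $0<\theta\le1$. We have $\Phi(x)\le x^2$ on $[-1,1]$. Wu's inequality and the variational formula for entropy therefore give
\[
\Ent(e^{\theta F})\le\theta^2\,\E\big[e^{\theta F}V(F)\big]\le\tfrac{\theta^2}2\Big(\Ent(e^{\theta F})+L\,\E e^{\theta F}\Big).
\]
Hence $\Ent(e^{\theta F})\le\theta^2L\,\E e^{\theta F}$, that is, $\frac d{d\theta}\big(\theta^{-1}\log\E e^{\theta F}\big)\le L$. Integrate over $(0,1]$.
\end{proof}

\section{Notation}

Fix an integer $\ell\ge2$. A \emph{cell} is a dyadic subcube of $Q$ of side $2^{-\ell}$. A \emph{corner} is a box $[0,y)=\prod_i[0,y_i)$ which is a union of cells. There are at most $(2^\ell+1)^d$ corners.

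For an interval $I$, let $h_I$ equal $1$ on its left half, $-1$ on its right half and $0$ elsewhere. The Haar function of \emph{level} $0$ on $[0,1)$ is the constant $1$. Those of level $r\ge1$ are the $h_I$ with $I$ dyadic of length $2^{1-r}$. Let $\cH$ consist of the products $h(x)=h_1(x_1)\cdots h_d(x_d)$ of Haar functions of levels at most $\ell$. The vector of levels is the \emph{type} of $h$, and the number of types is
\[
K=(\ell+1)^d .
\]
Write $|h|$ for the volume of the support of $h$, so that $|h|=\int h^2$. The supports of the functions of one type partition $Q$, and $\cH$ is an orthogonal basis of the functions which are constant on cells. The volume $|h|$ is a power of $2$ determined by the type, and
\begin{equation}\label{eq:types}
\text{each volume is shared by at most $2K/(\ell+1)$ types.}
\end{equation}

Call $f=\sum_{h\in\cH}\alpha_hh$ \emph{admissible} if $|\alpha_h|\le1$ for all $h$, and at most one $h$ of each type has $\alpha_h\ne0$. The indicator of a corner is admissible, because $\int_0^yh_I=0$ unless $y$ is interior to $I$. For every $x\in Q$, the function $\varphi_x=\sum_hh(x)h$ is admissible as well.

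We identify a function on $\Omega$ with the signed measure of which it is the density. We write $\ip a\xi=\int_\Omega a\,d\xi$, and $\|\cdot\|$ for the norm of $L^2(\Omega)$.

\section{Upper bound on \texorpdfstring{$\Dis(Z^n)$}{Dis}}

This section is devoted to the following proposition.

\begin{propos}\label{prop:upper}
For $n\ge n_0(d,\beta)$ there is a $(1+\beta)$-thinning strategy such that
\[
\Pr\Big(\max_{t\le n}\Dis(Z^t)>C\beta^{-1}\log^{d+1/2}n\Big)\le\frac1n .
\]
\end{propos}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Place the points in consecutive blocks of lengths $n_k=2^{2^k}$, using Proposition~\ref{prop:upper} in each block which is long enough. Almost surely only finitely many blocks violate its bound. Discrepancy is subadditive under concatenation. So if $n$ falls in block $k$, then
\[
\Dis(Z^n)\le C\beta^{-1}\sum_{i\le k}\log^{d+1/2}n_i+O(1).
\]
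The sum is at most twice its last term, and $\log n_k=2\log n_{k-1}\le2\log n$.
\end{proof}

We deduce Proposition~\ref{prop:upper} from an idealized statement, in which Poisson noise is cancelled by a bounded continuous flow of mass.

\begin{propos}\label{prop:drift}
Let $\eps\in(0,1]$, $\ell\ge\ell_0(d,\eps)$, $0<T\le2^\ell$ and $\rho,b\in(0,1]$. Let $N$ be a Poisson process of intensity $\rho$ on $\Omega$. Let $w:\Omega\to[0,b]$ be deterministic and measurable, and put $\xi_0=w\cdot(N-\rho\Leb)$. There is a random function $u$ on $\Omega$ with $|u|\le\eps\rho b$, such that $u(\cdot,t)$ depends only on the restrictions of $N$ and $w$ to times before $t$, and such that for every corner $B$ and every $t\le T$,
\[
\Pr\Big(\big|(\xi_0-u)\big(B\times[0,t)\big)\big|>Cb\,\eps^{-1}\ell^{d+1/2}\Big)\le2^{-(d+4)\ell}.
\]
\end{propos}

The function $u$ will be given by an explicit formula. In particular it is jointly measurable when $w$ depends measurably on a parameter.

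\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Let $\ell=\lceil\log_2n\rceil+1$, $T=2^\ell$ and $\eps=\beta/16$. We construct a random sequence with small discrepancy, and then check that Lemma~\ref{lem:realize} applies to it.

\emph{Weights.} Take independent Poisson processes $N_0,\dots,N_\ell$ on $Q\times[0,\infty)$, with intensities $\rho_0=1$ and $\rho_m=\beta2^{-m-1}$ for $m\ge1$. Their total intensity is $1+\beta'$, where $\beta'\le\beta/2$. The flow which corrects each process will be carried by weights on the next one.

Put $b_m=2^{-m}$ and $w_0=1$. Let $m<\ell$, and suppose that $w_m:\Omega\to[0,b_m]$ has been defined in terms of $N_0,\dots,N_{m-1}$. Condition on these processes, and let $u_m$ be given by Proposition~\ref{prop:drift} for $N_m$ and $w_m$. Set
\[
w_{m+1}=\frac{b_{m+1}}2-\frac{u_m}{\rho_{m+1}} .
\]
Since $\eps\rho_mb_m\le\rho_{m+1}b_{m+1}/2$, this function takes values in $[0,b_{m+1}]$. Each $w_m(\cdot,t)$ depends only on the points which arrive before time $t$. With $u_\ell=0$ and $\bar\rho=1+\sum_{m=1}^\ell\rho_mb_m/2$ we have
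\begin{equation}\label{eq:weights}
\sum_{m=0}^\ell w_mN_m-\bar\rho\Leb=\sum_{m=0}^\ell\Big(w_m\cdot(N_m-\rho_m\Leb)-u_m\Big).
\end{equation}

Except on an event of probability $2^{-3\ell}$, at most $4T$ points arrive by time $T$, and at most $\ell$ arrive in each interval $[t,t+1)$ with integer $t<T$. In that case the term $m=\ell$ in \eqref{eq:weights} has total variation at most $5$. For the other terms we use Proposition~\ref{prop:drift}, a union bound and $\sum_mb_m\le2$. Thus, except with probability $C\ell2^{-3\ell}$, the measure \eqref{eq:weights} is at most $C\beta^{-1}\ell^{d+1/2}$ in absolute value on all sets $B\times[0,t)$, with $B$ a corner and $t\le T$ an integer.

\emph{Rounding.} List the points of all the processes in order of arrival. We turn their weights into zeros and ones digit by digit, as in \cite{LSV}, using $\ell$ independent copies of the algorithm of Lemma~\ref{lem:KRR}, each with $4T$ steps.

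When a point arrives at $x$, first round its weight down to a multiple of $2^{-\ell}$. Then do the following for $k=\ell,\dots,1$. If the current weight is an odd multiple of $2^{-k}$, give copy $k$ the unit vector $K^{-1/2}(h(x))_{h\in\cH}$, and add $2^{-k}$ times the returned sign to the weight. Otherwise give copy $k$ the zero vector. Keep the point if its final weight is $1$. After time $T$, or after $4T$ arrivals, keep exactly the points of $N_0$. Note that every point of $N_0$ is kept. Let $Z$ be the sequence of kept locations.

The input of copy $k$ is independent of its own randomness. Write $\one_B=\sum\alpha_hh$ for a corner $B$, so that $\sum\alpha_h^2\le K$. The change which copy $k$ makes to the total weight in $B$ is $2^{-k}\sqrt K$ times the inner product of $(\alpha_h)$ with its signed sum. By Lemma~\ref{lem:KRR} and a union bound, except with probability $2^{-3\ell}$, this change is at most $C2^{-k}K\sqrt\ell$ for all $k$, all corners and all prefixes. The initial rounding down costs at most $4$ in total.

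\emph{Discrepancy.} We conclude that, with probability at least $1-1/n$, for every integer $t\le T$ and every corner $B$, the number of points kept in $B$ before time $t$ is within $C\beta^{-1}\ell^{d+1/2}$ of $\bar\rho t|B|$. Taking $B=Q$ shows that at least $n$ points are kept by time $T$. It also allows us to replace $\bar\rho t$ by the number of kept points. Passing to prefixes which end between integer times costs at most $\ell$. Any box $[0,y)$ lies between two corners whose volumes differ by at most $d2^{-\ell}$, so passing to such boxes costs at most $d$. Passing to general boxes costs a factor $2^d$, by inclusion--exclusion.

\emph{Realization.} Condition on the randomness of the rounding algorithms, and on all arrivals up to and including $Z_t$. The later arrivals have independent uniform locations. Each of them, independently, belongs to $N_0$ with probability $1/(1+\beta')$, and only the others can be discarded. Hence, for measurable $E\subset Q$, the conditional probability that $Z_{t+1}\in E$ lies between
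\[
\frac{|E|}{1+\beta'}\qquad\text{and}\qquad\sum_{r\ge0}\Big(\frac{\beta'}{1+\beta'}\Big)^r|E|=(1+\beta')|E| .
\]
The same bounds then hold conditionally on $Z^t$, and Lemma~\ref{lem:realize} completes the proof.
\end{proof}

It remains to prove Proposition~\ref{prop:drift}. By rescaling time and weights we may assume that $\rho=b=1$.

\subsection{Linear feedback}

For a \emph{gain} $q\in(0,1]$ put $\lambda_h=q|h|/K$ and $\Lambda_q=K/\sqrt q$. For an admissible $f=\sum\alpha_hh$, a time $t\le T$ and a finite signed measure $\xi$ on $\Omega$, define
\[
a^q_{f,t}(y,s)=\one_{\{s<t\}}\sum_h\alpha_hh(y)e^{-\lambda_h(t-s)},\qquad(A_q\xi)(x,t)=\frac qK\ip{a^q_{\varphi_x,t}}{\xi}.
\]
Thus $A_q\xi$ is the flow which removes the $h$-component of the accumulated noise at rate $\lambda_h$. Part (a) below computes the error which it leaves.

\begin{lemma}\label{lem:filter}
Let $f$ be admissible and let $a=a^q_{f,t}$.
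\begin{enumerate}
\item[(a)] $\int_{Q\times[0,t)}f\,d(\xi-A_q\xi)=\ip a\xi$.
\item[(b)] $\|a\|\le\Lambda_q$, and $\int_Qa(y,s)^2\,dy\le\dfrac{C\Lambda_q^2}{\ell(t-s)}$ for $s<t$.
\item[(c)] We can write $a=a'+a''$, where $a'$ vanishes from time $t$ on and satisfies the bounds in (b), while $\|a'\|_\infty\le CK\ell^{-1}\log\ell$ and $\|a''\|\le\Lambda_q\ell^{-2}$.
\item[(d)] If $f$ is the indicator of a corner, then $\|a\|_\infty\le CK/\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
By orthogonality,
\[
\int_Qh(x)(A_q\xi)(x,r)\,dx=\int_{s<r}\lambda_he^{-\lambda_h(r-s)}h(y)\,d\xi(y,s).
\]
Integrating over $r\in[0,t)$ gives (a) for $f=h$, and hence for all $f$.

Put $\tau=t-s$. Then $\int_Qa(y,s)^2dy=\sum_h\alpha_h^2|h|e^{-2\lambda_h\tau}$, and there are at most $K$ nonzero terms. Each has integral at most $K/(2q)$ over $\tau>0$, which gives the first bound in (b). Each is at most $\frac K{q\tau}\cdot\lambda_h\tau e^{-2\lambda_h\tau}$. Now $\sum_{i\in\mathbb Z}2^ix\,e^{-2^{i+1}x}\le C$ for all $x>0$, so \eqref{eq:types} gives the second bound.

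Let $a''(\cdot,s)$ collect the terms with $\lambda_h\tau\le\ell^{-4}$, and $a'(\cdot,s)$ the others. The proof of (b) applies to $a'$. Each nonzero term contributes at most $|h|\ell^{-4}/\lambda_h=K\ell^{-4}/q$ to $\|a''\|^2$. The sum of $e^{-\lambda\tau}$ over the distinct rates $\lambda>\ell^{-4}/\tau$ is at most $C\log\ell$. Together with \eqref{eq:types}, this proves (c).

For (d), fix the levels in coordinates $2,\dots,d$ and sum over the first level. The partial sums of the Haar expansion of $\one_{[0,y_1)}$ are conditional expectations, so they lie in $[0,1]$. The factor $e^{-\lambda_h\tau}$ is monotone in the first level. Summation by parts bounds the sum by $2$, and there are $K/(\ell+1)$ such sums.
\end{proof}

The kernel of $A_q$ is
\[
k_q(x,t;y,s)=\one_{\{s<t\}}\,\frac qK\sum_hh(x)h(y)e^{-\lambda_h(t-s)} .
\]
It is symmetric in $x$ and $y$, so the computation in (b) gives, for all $z,\zeta\in\Omega$,
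\begin{equation}\label{eq:kernel}
|k_q|\le q,\qquad\|k_q(\zeta;\cdot)\|^2\le q,\qquad\|k_q(\cdot\,;z)\|^2\le q,\qquad\int_Qk_q(x,t;y,s)^2dx\le\frac{Cq}{\ell(t-s)} .
\end{equation}

For $0\le s<t\le T$ define
\[
\omega(r)=\sqrt{\frac{r-s}{t-r}},\qquad\|g\|_\omega^2=\int_s^t\omega(r)\int_Qg(x,r)^2\,dx\,dr .
\]

\begin{lemma}\label{lem:weighted}
The operator $A_q$ is a contraction of $L^2(\Omega)$. If $g$ vanishes before time $s$, then so does $A_qg$, and $\|A_qg\|_\omega\le2\|g\|_\omega$.
\end{lemma}
\begin{proof}
The operator annihilates the functions which are orthogonal to $\cH$ at every time. It acts on the coefficient of $h$ by convolution in time with $\kappa(r)=\lambda_he^{-\lambda_hr}\one_{\{r>0\}}$, which has integral $1$. This proves the first claim, and reduces the second to functions $g$ of time alone.

Chebyshev's inequality for oppositely monotone functions gives
\[
\int_s^r\frac{\kappa(r-v)}{\sqrt{v-s}}\,dv\le\frac2{\sqrt{r-s}},\qquad\int_v^t\frac{\kappa(r-v)}{\sqrt{t-r}}\,dr\le\frac2{\sqrt{t-v}} .
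\]
By the first of these and Cauchy--Schwarz,
\[
(\kappa*g)(r)^2\le\frac2{\sqrt{r-s}}\int_s^r\kappa(r-v)\sqrt{v-s}\,g(v)^2\,dv .
\]
Multiply by $\omega(r)$, integrate over $r$, and use the second.
\end{proof}

\subsection{Passing on the overflow}

Let $J=\lceil2\log_2\log\ell\rceil$. Define thresholds and gains by
\[
\eps_j=\eps2^{-j-2},\qquad\sqrt{q_j}=\eps_j2^{-j-1}\qquad(1\le j\le J),\qquad\qquad q_{J+1}=\ell^{-1/2}.
\]
We write $\ell^{o(1)}$ for any factor bounded by a fixed power of $\log\ell$ times a constant depending on $d$ and $\eps$. For instance, $2^j$ and $1/\eps_j$ are $\ell^{o(1)}$ when $j\le J$.

Fix a smooth odd function $\chi$ with $0\le\chi'\le1$, such that $\chi'=0$ on $[-\frac12,\frac12]$ and $\chi'=1$ outside $[-1,1]$. Then $|x-\chi(x)|\le1$ for all $x$. Fix also a smooth $\psi:\R\to[0,1]$ which vanishes on $[-\frac18,\frac18]$ and equals $1$ outside $(-\frac14,\frac14)$. Put $\chi_j(x)=\eps_j\chi(x/\eps_j)$ and $\psi_j(x)=\psi(x/\eps_j)$.

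Starting from $\xi_0$, define random functions on $\Omega$ by
\[
U_j=A_{q_j}\xi_{j-1}\quad(1\le j\le J+1),\qquad\xi_j=\chi_j(U_j)-\E\chi_j(U_j)\quad(1\le j\le J).
\]
Here $U_j$ is the flow requested by the $j$-th loop, and $\xi_j$ is the part of it which is passed on to the next loop. All these functions have mean zero at every point. Let $\widehat U$ be $U_{J+1}$ clipped to $[-\eps/2,\eps/2]$, and set
\[
u=\sum_{j=1}^J(U_j-\xi_j)+\widehat U .
\]
The function $U_j-\xi_j$ is obtained by centring $U_j-\chi_j(U_j)$, so it is bounded by $2\eps_j$. Hence $|u|\le\eps$. Moreover, $u(\cdot,t)$ involves $N$ and $w$ only before time $t$. Finally,
\begin{equation}\label{eq:telescope}
\xi_0-u=\sum_{j=0}^J\big(\xi_j-A_{q_{j+1}}\xi_j\big)+\big(U_{J+1}-\widehat U\big).
\end{equation}

The next lemma is deterministic. It bounds the effect of one additional point.

\begin{lemma}\label{lem:influence}
The following hold for every configuration, every $z\in\Omega$ and every $1\le j\le J$.
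\begin{enumerate}
\item[(a)] $|D_z\xi_j|\le|D_zU_j|\le\sqrt{q_j}$ pointwise, and $\|D_zU_j\|\le1$.
\item[(b)] If $a$ vanishes from time $t$ on and satisfies the bounds of Lemma~\ref{lem:filter}(b) with gain $q$, then $\ip{|a|}{|D_zU_j|}\le C2^j\Lambda_q/\ell$.
\item[(c)] For every $g\in L^2(\Omega)$,
\[
\int_\Omega\ip g{D_z\xi_j}^2\,dz\le C\|g\|^2,\qquad\int_\Omega\ip g{D_z\psi_j(U_j)}^2\,dz\le C\eps_j^{-2}\|g\|^2 .
\]
The first of these bounds holds also for $j=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $D_zU_1=w(z)k_{q_1}(\cdot\,;z)$ and $D_zU_{j+1}=A_{q_{j+1}}D_z\xi_j$. Since $\chi_j$ is $1$-Lipschitz, $|D_z\xi_j|\le|D_zU_j|$. The bound $\|D_zU_j\|\le1$ now follows by induction from \eqref{eq:kernel} and Lemma~\ref{lem:weighted}. Also $|D_zU_1|\le q_1$, and $|D_zU_j|\le\sqrt{q_j}\,\|D_z\xi_{j-1}\|$ for $j\ge2$. This proves (a).

For (b), let $z=(y,s)$. The function $D_zU_j$ vanishes before time $s$, so we may assume that $s<t$. Since $\int_s^t\big((r-s)(t-r)\big)^{-1/2}dr=\pi$, the last bound in \eqref{eq:kernel} gives $\|D_zU_1\|_\omega^2\le C/\ell$. By Lemma~\ref{lem:weighted}, $\|D_zU_j\|_\omega\le C2^j/\sqrt\ell$. The same integral shows that
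\[
\int_s^t\frac1{\omega(r)}\int_Qa(x,r)^2\,dx\,dr\le\frac{C\Lambda_q^2}{\ell}.
\]
Part (b) follows by Cauchy--Schwarz.

For (c), fix the configuration. For a random function $W$ on $\Omega$, let $M(W)$ be the norm of the operator on $L^2(\Omega)$ which maps $g$ to the function $z\mapsto\ip g{D_zW}$. Write $M_j=M(\xi_j)$. Since $\ip g{D_z\xi_0}=w(z)g(z)$, we have $M_0\le1$. Since $A_{q_j}$ is a contraction, $M(U_j)\le M_{j-1}$. Taking $g=k_{q_j}(\zeta;\cdot)$ in the definition of $M_{j-1}$ gives
\begin{equation}\label{eq:row}
\int_\Omega\big(D_zU_j(\zeta)\big)^2dz\le M_{j-1}^2\,q_j\qquad(\zeta\in\Omega).
\end{equation}
By (a), the integral of the same kernel $(D_zU_j(\zeta))^2$ over $\zeta$ is at most $1$. By Schur's test, this kernel defines an operator of norm at most $M_{j-1}\sqrt{q_j}$.

For a smooth function $\phi$, Taylor's theorem gives
\[
\big|D_z\phi(U_j)-\phi'(U_j)D_zU_j\big|\le\|\phi''\|_\infty(D_zU_j)^2 .
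\]
Therefore
\[
M\big(\phi(U_j)\big)\le M_{j-1}\big(\|\phi'\|_\infty+\|\phi''\|_\infty\sqrt{q_j}\big).
\]
With $\phi=\chi_j$ this gives $M_j\le(1+C2^{-j})M_{j-1}$, so $M_j\le C$ for all $j$. With $\phi=\psi_j$ it gives the second bound in (c).
\end{proof}

By part (a) and \eqref{eq:row}, Lemma~\ref{lem:conc} applies to $\pm U_j(\zeta)/\sqrt{q_j}$ with $V\le C$. Consequently, overflow is rare:
\begin{equation}\label{eq:rare}
p_j:=\sup_\zeta\E\psi_j\big(U_j(\zeta)\big)\le\sup_\zeta\Pr\Big(|U_j(\zeta)|>\frac{\eps_j}8\Big)\le C\exp\big(-2^{j-2}\big).
\end{equation}
We next show that, against our test functions, $\xi_j$ behaves like white noise of intensity $p_j$.

\begin{lemma}\label{lem:mgf}
Let $\ell\ge\ell_0(d,\eps)$, $1\le j\le J$ and $q\in(0,1]$. Let $f$ be admissible, and put $F=\ip{a^q_{f,t}}{\xi_j}/\Lambda_q$. Then, for $|x|\le\ell^{4/5}$,
\[
\log\E e^{xF}\le C(p_j+\ell^{-4})x^2+q\,x^4\,\ell^{-2+o(1)} .
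\]
\end{lemma}
\begin{proof}
Write $a=a^q_{f,t}=a'+a''$ as in Lemma~\ref{lem:filter}(c), and put
\[
G=\Lambda_q^{-2}\ip{(a')^2}{\psi_j(U_j)} .
\]
Recall that $|D_zU_j|\le\sqrt{q_j}\le\eps_j/4$. Hence $D_z\xi_j$ vanishes wherever $|U_j|\le\eps_j/4$, and so $D_z\xi_j=\psi_j(U_j)D_z\xi_j$. As Lemma~\ref{lem:influence}(c) holds for each configuration separately, we may apply it with $g=a\psi_j(U_j)$. This gives
\[
V(F)\le C\Lambda_q^{-2}\|a\psi_j(U_j)\|^2\le C(G+\ell^{-4}).
\]
By parts (a) and (b) of the same lemma, $|D_zF|\le\ell^{-1+o(1)}$. Since $\E F=0$, Lemma~\ref{lem:conc} yields
\begin{equation}\label{eq:firstuse}
\log\E e^{xF}\le Cx^2\ell^{-4}+\log\E e^{Cx^2G}.
\end{equation}

We now apply Lemma~\ref{lem:conc} to $G$. We have $\E G\le p_j$, and
\[
\mu:=\|a'\|_\infty/\Lambda_q\le\sqrt q\,\ell^{-1+o(1)} .
\]
Parts (b) and (c) of Lemma~\ref{lem:influence} give
\[
|D_zG|\le\frac{C\mu}{\eps_j}\cdot\frac{2^j}\ell\le\ell^{-2+o(1)},\qquad V(G)\le\frac{C\mu^2}{\eps_j^2}\le q\,\ell^{-2+o(1)} .
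\]
Since $x^2\le\ell^{8/5}$, Lemma~\ref{lem:conc} applies to $Cx^2G$. It bounds the last term of \eqref{eq:firstuse} by $Cp_jx^2+qx^4\ell^{-2+o(1)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:drift}]
Let $f=\one_B$. For $0\le j\le J$ put $q=q_{j+1}$, and let $\Lambda_qF_j=\ip{a^q_{f,t}}{\xi_j}$. By \eqref{eq:telescope} and Lemma~\ref{lem:filter}(a),
\begin{equation}\label{eq:total}
\big|(\xi_0-u)(B\times[0,t))\big|\le\sum_{j=0}^J\Lambda_{q_{j+1}}|F_j|+\int_\Omega|U_{J+1}-\widehat U| .
\end{equation}
We claim that $\log\E e^{\pm x_jF_j}\le C\ell$, where $x_j=8^j\sqrt\ell$ for $j<J$ and $x_J=\ell^{4/5}$.
\begin{itemize}
\item For $j=0$, Lemma~\ref{lem:filter}(b),(d) gives $V(F_0)\le1$ and $|D_zF_0|\le C/\ell$. The claim follows from Lemma~\ref{lem:conc}.
\item For $1\le j<J$, Lemma~\ref{lem:mgf} gives the bound $C64^jp_j\ell+\ell^{o(1)}$, and $64^jp_j\le C$ by \eqref{eq:rare}.
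\item For $j=J$ we have $2^J\ge\log^2\ell$, so $p_J\le\ell^{-4}$ by \eqref{eq:rare}. Since $q_{J+1}=\ell^{-1/2}$, Lemma~\ref{lem:mgf} gives the bound $\ell^{7/10+o(1)}$.
\end{itemize}
Thus, for each $j$, we have $|F_j|\le C\ell/x_j$ except with probability $2^{-(d+5)\ell}$. For $j<J$ we have $\Lambda_{q_{j+1}}=32\cdot4^jK/\eps$, while $\Lambda_{q_{J+1}}=K\ell^{1/4}$. Outside the exceptional events, the sum in \eqref{eq:total} is therefore at most
\[
\sum_{j<J}C2^{-j}\eps^{-1}K\sqrt\ell+CK\ell^{9/20}\le C\eps^{-1}\ell^{d+1/2}.
\]

It remains to bound the integral in \eqref{eq:total}. The estimate for $j=J$ holds for every admissible $f$. For $f=\varphi_x$ we have $U_{J+1}(x,t)=\ell^{-1/4}F_J$. Hence
\[
\E\exp\big(\ell^{21/20}|U_{J+1}(x,t)|\big)\le2e^{C\ell}.
\]
Since $|U_{J+1}-\widehat U|=(|U_{J+1}|-\eps/2)_+$, the integral has expectation at most
\[
2T\exp\big(C\ell-\eps\ell^{21/20}/2\big)\le2^{-(d+5)\ell}.
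\]
By Markov's inequality it exceeds $1$ with probability at most $2^{-(d+5)\ell}$. A union bound over the $J+2$ exceptional events finishes the proof.
\end{proof}

\section{Lower bound on \texorpdfstring{$\AvDis(Z^n)$}{AvDis} for any strategy}

Both lower bounds follow from one statement: a random sequence cannot have small discrepancy unless it has lost much of its entropy. We write $\KL$ for relative entropy, $H$ for Shannon entropy and $\TV$ for total variation distance.

\begin{propos}\label{prop:lower}
Let $\kappa>0$ and $n\ge n_0(d,\kappa)$. If the law of $Z^n$ has relative entropy at most $\kappa n$ with respect to the uniform law on $Q^n$, then
\[
\E\AvDis(Z^n)\ge c\,e^{-3\kappa}\kappa^{-1/2}\log^{d+1/2}n .
\]
\end{propos}

\begin{proof}[Proof of Theorem~\ref{thm:offline} and of the lower bound in Theorem~\ref{thm:main}]
Let $E_\kappa\subset Q^n$ be the set of sequences whose $\AvDis$ is smaller than the bound in the proposition. Its volume satisfies $|E_\kappa|\le e^{-\kappa n}$. Otherwise the uniform law on $E_\kappa$, whose relative entropy is $\log(1/|E_\kappa|)$, would contradict the proposition.

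For Theorem~\ref{thm:offline}, take $\kappa=k+1$ and use a union bound over the at most $2^{kn}$ choices of indices.

For Theorem~\ref{thm:main}, take $\kappa=2\beta^2$. By Lemma~\ref{lem:realize}, each conditional density $g$ satisfies $\int g^2=1+\int(g-1)^2\le1+\beta^2$. The density of $Z^n$ therefore has squared $L^2$ norm at most $e^{\beta^2n}$. By Cauchy--Schwarz, $\Pr(Z^n\in E_\kappa)\le e^{-\beta^2n/2}$. Apply the Borel--Cantelli lemma.
\end{proof}

In this section $\ell$ is even. Let $\cM$ be the space of signed measures on $Q$ whose density is constant on cells. We identify $\cM$ with the Euclidean space $\R^\cH$ through the coordinates $\nu_h=\int h\,d\nu$. Let $\|\nu\|_*$ be the maximum of $|\nu(B)|$ over corners $B$. Since $\nu([0,y))$ is multilinear in $y$ on each cell, $\|\nu\|_*$ bounds $|\nu([0,y))|$ for all $y$.

For a cell $z$, let $v_z\in\cM$ be the uniform probability measure on $z$ minus Lebesgue measure. Its coordinates are $h(z)$ for $h\ne1$, and $0$ for $h=1$. We first show that a random element of $\cM$ must be large if its law is insensitive to the addition of one point.

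\begin{lemma}\label{lem:base}
There is $\eta=\eta(d)\in(0,1)$ with the following property. If $R$ is a finitely supported random element of $\cM$ and $\TV(R+v_z,R)\le\eta$ for all cells $z$, then $\E\|R\|_*\ge\ell^{d+1/2}$.
\end{lemma}
\begin{proof}
Let $\gamma=\sqrt\eta$ and $\sigma=\sqrt K/\gamma$. Put $Y=R+\sigma G$, where $G$ is an independent standard Gaussian vector in $\cM$. By admissibility, $G(B)$ has variance at most $K$ for every corner $B$. Therefore
\begin{equation}\label{eq:noise}
\E\|\sigma G\|_*\le C\sigma\sqrt{K\ell}\le C\gamma^{-1}\ell^{d+1/2}.
\end{equation}
We show that $\E\|Y\|_*$ is much larger than this when $\gamma$ is small.

\emph{The score is small.} Let $f$ be the density of $Y$, and let $S=\nabla\log f(Y)=-\E(G\mid Y)/\sigma$. For $v=v_z$ we have $|v|/\sigma\le\gamma$. Since $f$ is a mixture of Gaussian densities, $\int|\partial_v^2f|\le\gamma^2$. Taylor's theorem gives
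\[
\E|\ip Sv|=\int|\partial_vf|\le\int|f(\cdot+v)-f|+\frac{\gamma^2}2\le3\gamma^2 .
\]
By Jensen's inequality, $\E\ip Sv^4\le3\gamma^4$. H\"older's inequality then gives
\[
\E\ip Sv^2\le(3\gamma^2)^{2/3}(3\gamma^4)^{1/3}=3\gamma^{8/3}.
\]
Averaging over $z$ and using orthogonality, we obtain
\begin{equation}\label{eq:score}
\sum_{h\ne1}|h|\,\E S_h^2\le3\gamma^{8/3}.
\end{equation}

\emph{A recursion for the maximum.} Let $\mathcal I$ consist of the dyadic intervals of length $4^{-i}$ with $0\le i<\ell/2$. Denote the quarters of $I\in\mathcal I$, from left to right, by $I_1,\dots,I_4$. For $y\in[0,1)^{d-1}$ and an interval $I$, let $m_y(I)$ be the maximum of $Y([0,r)\times[0,y))$ over $r$ in the closure of $I$. Put $\Phi_{I,y}=m_y(I_3)-m_y(I_1)$.

The number $m_y(I)$ is at least $\max(m_y(I_1),m_y(I_3))$, and at least the average of $m_y(I_2)$ and $m_y(I_4)$. Averaging these two bounds gives
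\[
m_y(I)\ge\frac14\sum_{i=1}^4m_y(I_i)+\frac14|\Phi_{I,y}| .
\]
Multiply by $|I|$ and sum over $\mathcal I$. The sum telescopes, and we get
\begin{equation}\label{eq:tree}
\sum_{I\in\mathcal I}|I|\,|\Phi_{I,y}|\le8\|Y\|_* .
\end{equation}

\emph{A direction which moves $\Phi_{I,y}$.} Let $g=h_{P_2}\otimes\dots\otimes h_{P_d}$ range over the products of $d-1$ Haar functions with levels in $\{1,\dots,\ell\}$. For $d=1$ the only such product is the constant $1$. For an interval $P$, let $b_P$ equal $1$ on its middle half, $-1$ on its two outer quarters and $0$ elsewhere. Put $b_g=b_{P_2}\otimes\dots\otimes b_{P_d}$. Each $b_P$ is the difference of the Haar functions of the two halves of $P$. Hence the $b_g$ are orthogonal, and $\int b_g^2=|g|$.

Let $e_{I,y}\in\cM$ have density
\[
(x_1,x')\longmapsto\frac{\one_{I_2}(x_1)-\one_{I_4}(x_1)}{|I_2|}\sum_gb_g(y)\frac{g(x')}{|g|} .
\]
Adding $\theta e_{I,y}$ to $Y$, for any real $\theta$, leaves $m_y(I_1)$ unchanged. It adds $\theta A(y)$ to $m_y(I_3)$, and hence to $\Phi_{I,y}$, where
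\[
A(y)=\sum_gb_g(y)\,\frac1{|g|}\int_{[0,y)}g .
\]
At most one $g$ of each type contributes to $A(y)$, so $|A|\le\ell^{d-1}$. The function $r\mapsto|P|^{-1}\int_0^rh_P$ is a tent of height $1/2$ on $P$, and its integral against $b_P$ is $|P|/8$. Hence $\int A=(\ell/8)^{d-1}$, and so
\begin{equation}\label{eq:amplitude}
\int|A(y)|^{1/2}\,dy\ge c\,\ell^{(d-1)/2}.
\end{equation}

Let $I^-$ and $I^+$ be the left and right halves of $I$. Computing coordinates, we find
\[
\ip S{e_{I,y}}=\sum_gb_g(y)\big(2S_{h_I\otimes g}-S_{h_{I^-}\otimes g}+S_{h_{I^+}\otimes g}\big).
\]
Each element of $\cH$ appears here for at most one $I\in\mathcal I$. So the orthogonality of the $b_g$ and \eqref{eq:score} give
\begin{equation}\label{eq:fisher}
\sum_{I\in\mathcal I}|I|\int\E\ip S{e_{I,y}}^2\,dy\le12\sum_{h\ne1}|h|\,\E S_h^2\le36\gamma^{8/3}.
\end{equation}

\emph{Conclusion.} Fix $I$ and $y$ with $A(y)\ne0$, and abbreviate $\Phi=\Phi_{I,y}$ and $e=e_{I,y}$. Let $L=2\E|\Phi|$, which is positive. Let $\widehat\Phi$ be $\Phi$ clipped to $[-L,L]$; this is a bounded Lipschitz function of $Y$. Markov's inequality and integration by parts give
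\[
\frac{|A(y)|}2\le|A(y)|\,\Pr(|\Phi|<L)=\big|\E\,\partial_e\widehat\Phi\big|=\big|\E\,\widehat\Phi\ip Se\big|\le2\,\E|\Phi|\cdot\E|\ip Se| .
\]
Take square roots, and integrate over $(I,y)$ against the measure $|I|\,dy$, whose total mass is $\ell/2$. By Cauchy--Schwarz and \eqref{eq:tree}--\eqref{eq:fisher},
\[
c\,\ell^{d+1}\le\E\|Y\|_*\cdot\sqrt\ell\,\gamma^{4/3}.
\]
Together with \eqref{eq:noise}, this yields
\[
\E\|R\|_*\ge\big(c\gamma^{-4/3}-C\gamma^{-1}\big)\ell^{d+1/2}.
\]
The factor in parentheses is at least $1$ when $\gamma$ is small enough.
\end{proof}

Scaling and convolution extend the lemma to every level of insensitivity.

\begin{lemma}\label{lem:amplify}
Let $0<\theta<1$. If $R$ is a finitely supported random element of $\cM$ and $\TV(R+v_z,R)\le\theta$ for all cells $z$, then $\E\|R\|_*\ge c\,\frac{1-\theta}\theta\,\ell^{d+1/2}$.
\end{lemma}
\begin{proof}
If $\theta\le\eta$, let $m=\lfloor\eta/\theta\rfloor$. Then $\TV(R+mv_z,R)\le\eta$, so Lemma~\ref{lem:base} applies to $R/m$.

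If $\theta>\eta$, we use Mineka's coupling \cite{Min}. Let $\Sigma$ be the sum of $m=\lceil\eta^{-2}/(1-\theta)\rceil$ independent copies of $R$. Fix $z$, and let $\pi$ be the law of $R$. The measure $\pi_0=\min(\pi,\pi(\cdot+v_z))$ has mass $p\ge1-\theta$, and $\pi\ge\frac12(\pi_0+\pi_0(\cdot-v_z))$. We may therefore sample each copy so that, with probability $p$, it has the form $W+\iota v_z$, where $\iota$ is a fair bit independent of $W$.

Condition on everything except these bits. If there are $r$ of them, then $\Sigma$ is a fixed vector plus a $\mathrm{Bin}(r,\frac12)$ multiple of $v_z$. A shift by $v_z$ changes this conditional law by at most $(r+1)^{-1/2}$ in total variation. Since $r\sim\mathrm{Bin}(m,p)$,
\[
\TV(\Sigma+v_z,\Sigma)\le\Big(\E\frac1{r+1}\Big)^{1/2}\le(pm)^{-1/2}\le\eta .
\]
Lemma~\ref{lem:base} now gives $m\,\E\|R\|_*\ge\E\|\Sigma\|_*\ge\ell^{d+1/2}$.
\end{proof}

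\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $\ell$ be the largest even integer for which the number of cells, $M=2^{d\ell}$, is at most $\sqrt n$. Then $\ell\ge c\log n$. Translate the whole sequence, modulo $1$, by an independent uniform element of $(2^{-\ell}\mathbb Z/\mathbb Z)^d$. Let $z_1,\dots,z_n$ be the cells of the translated points. Neither operation increases the relative entropy with respect to the uniform law, so
\[
H(z_1,\dots,z_n)\ge n(\log M-\kappa).
\]

Put $R_t=\sum_{i\le t}v_{z_i}$. A translated corner is a union of at most $2^d$ boxes, so $\|R_t\|_*\le2^d\Dis(Z^t)$. Let $\tau$ be independent and uniform in $\{0,\dots,n-1\}$, and set
\[
R=R_\tau,\qquad X=z_{\tau+1},\qquad R'=R_{\tau+1}=R+v_X .
\]
Then $\E\|R\|_*\le2^d\,\E\AvDis(Z^n)$. We verify the hypothesis of Lemma~\ref{lem:amplify} for $R$.

The laws $\pi$ and $\pi'$ of $R$ and $R'$ share a common part of mass $1-1/n$. The remaining parts are the laws of $R_0$ and $R_n$, each with weight $1/n$. Hence $\TV(R,R')\le1/n$. Since $R_n$ takes at most $(n+1)^M$ values, we also have
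\[
H(R')-H(R)\le\frac{M\log(n+1)+\log(en)}n=o(1).
\]
By the chain rule, $H(X\mid R)\ge\log M-\kappa$. The pairs $(X,R)$ and $(X,R')$ determine each other, so
\[
H(X\mid R')=H(X\mid R)+H(R)-H(R')\ge\log M-\kappa-o(1).
\]

Let $P$ be the law of $(X,R)$. Define probability distributions
\[
P_1(z,\nu)=\frac{\pi(\nu)}M,\qquad P_2(z,\nu)=\frac{\pi'(\nu+v_z)}M .
\]
The two entropy bounds say that $\KL(P\,\|\,P_1)\le\kappa$ and $\KL(P\,\|\,P_2)\le\kappa+o(1)$. By Jensen's inequality,
\[
\frac1M\sum_z\sum_\nu\sqrt{\pi(\nu)\pi'(\nu+v_z)}\ge\E_P\sqrt{\frac{P_1}P\cdot\frac{P_2}P}\ge e^{-\kappa-o(1)}.
\]
Owing to the random translation, $\pi$ and $\pi'$ are invariant under translations of the grid. So the inner sum does not depend on $z$. This sum is the Hellinger affinity of $R+v_z$ and $R'$, and two laws with affinity $\alpha$ are at total variation distance at most $\sqrt{1-\alpha^2}$. Thus, for large $n$ and every cell $z$,
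\[
\TV(R+v_z,R)\le\sqrt{1-e^{-2\kappa-o(1)}}+\frac1n\le\theta:=\sqrt{1-e^{-3\kappa}} .
\]
Since $\theta\le\sqrt{3\kappa}$ and $1-\theta\ge e^{-3\kappa}/2$, the proposition follows from Lemma~\ref{lem:amplify}.
\end{proof}

\end{document}
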